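\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\SE}{{\mathcal E}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\begin{document}
\title[Uniformization of $\Q$-homology planes]
{Exactly two $\Q$-homology planes are uniformized by a bounded symmetric domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that exactly two smooth $\Q$-homology planes have a bounded symmetric domain as universal cover. Both are Kobayashi hyperbolic and aspherical, and both violate the weak rigidity conjecture $\chi(T_X(-\log D))=0$. We also show that $\chi(T_X(-\log D))\le 3$ for every smooth $\Q$-homology plane of general type, and that weak rigidity and Palka's negativity condition are equivalent for $\Z$-homology planes.
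\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction.}

In this paper a {\em $\Q$-homology plane} is a smooth complex algebraic surface $S$ with $H_i(S,\Q)=0$ for $i>0$. A {\em $\Z$-homology plane} is defined in the same way. Gurjar, Koras, Miyanishi and Russell \cite{GKMR} studied the finite groups acting on a $\Z$-homology plane of general type by passing to the quotient. We go in the other direction and ask what can cover a homology plane.

Consider the following two surfaces.

\medskip\noindent
(a) Let $B=\{u^3+v^3=1\}\subset\C^2$ and $\zeta=e^{2\pi i/3}$. Let $G_9=(\Z/3)^2$ act on $B\times B$ by
\[
(a,b)\cdot(u,v;u',v')=(\zeta^au,\zeta^bv;\zeta^{a+b}u',\zeta^{a-b}v').
\]
Put $S_9=(B\times B)/G_9$.

\medskip\noindent
(b) Let $B'$ be the curve $\C/\Z[i]$ with the four points $\{2z=\frac{1+i}2\}$ removed. The maps $x(z)=-z+\frac12$ and $y(z)=iz$ generate a group $G_{16}$ of order $16$ acting on $B'$. This group has an automorphism $\phi$ with $\phi(x)=xy^2$ and $\phi(y)=xy$. Put $S_{16}=(B'\times B')/G_{16}$, where $g$ acts as $(g,\phi(g))$.
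\medskip

Our main result is the following.
\medskip

\noindent
\textbf{Theorem 1.\ }{\em The surfaces $S_9$ and $S_{16}$ are non-isomorphic $\Q$-homology planes of general type, and their universal cover is the bidisk. Every $\Q$-homology plane whose universal cover is a bounded symmetric domain is isomorphic to one of them.}
\medskip

Let $(X,D)$ be a minimal simple normal crossing (SNC) completion of a $\Q$-homology plane $S$ of general type, and put
\[
h(S)=\chi(T_X(-\log D)).
\]
The {\em weak rigidity conjecture} asserts that $h(S)=0$. It goes back to Flenner and Zaidenberg \cite{FZ}, \cite[1.4]{Z2}, and is listed as open in \cite[\S1]{Pe}. Palka \cite[4.7]{Pa} proposed the stronger {\em negativity} condition $\kappa(K_X+\frac12D)=-\infty$. Pe\l ka \cite{Pe} classified the surfaces which satisfy it, and noted that it held in all known examples.
\medskip

\noindent
\textbf{Theorem 2.\ }{\em Let $S$ be $S_9$ or $S_{16}$.
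\begin{enumerate}
\item[{\rm(1)}] $S$ is complete Kobayashi hyperbolic. In particular, every holomorphic map $\C\to S$ is constant.
\item[{\rm(2)}] $S$ is aspherical, and $\pi_1(S)$ contains a product of two non-abelian free groups with finite index.
\item[{\rm(3)}] $S_9$ is $\Z[\frac13]$-acyclic and $S_{16}$ is $\Z[\frac12]$-acyclic.
\item[{\rm(4)}] Every model of $S$ over a finitely generated subring of a number field has only finitely many points over that ring.
\item[{\rm(5)}] $h(S)>0$, so the weak rigidity conjecture fails for $S$.
\end{enumerate}}
\medskip

By contrast, Biswas and Hajra \cite[Proposition 7.1]{BH} showed that an aspherical $\Q$-homology plane which is not of general type is contractible.

The last theorem describes what survives of weak rigidity.
\medskip

\noindent
\textbf{Theorem 3.\ }{\em Let $S=X\setminus D$ be a $\Q$-homology plane of general type.
\begin{enumerate}
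\item[{\rm(1)}] We have $0\le h(S)\le3$. The value $2$ occurs.
\item[{\rm(2)}] If $S$ is a $\Z$-homology plane, then $\kappa(K_X+\frac12D)=-\infty$ if and only if $h(S)=0$. Hence $S$ appears in the classification \cite[Theorem 1.6]{Pe} if and only if the components of $D$ satisfy $\sum_i(D_i^2+3)=10$.
\end{enumerate}}
\medskip

The Bogomolov--Miyaoka--Yau inequality gives $h(S)\le4$; our proof of (1) uses a vanishing theorem instead. We have not been able to decide whether $h(S)=0$ for every $\Z$-homology plane. By (2), this is exactly what is missing for a complete classification of these surfaces. We also do not know whether the value $3$ occurs.

The construction of $S_9$ and $S_{16}$ is an affine version of Beauville's free quotient of a product of two Fermat quintics \cite{Be}. Projective surfaces isogenous to a product were studied by Catanese \cite{C}, and those with $p_g=q=0$ were classified by Bauer, Catanese and Grunewald \cite{BCG}. We borrow their translation of the problem into group theory. The idea of contracting curves according to $K_X+\frac12D$, used for Theorem 3~(2), is due to Palka \cite{Pa}.

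\section{Preliminaries}

All varieties are complex, and general type means logarithmic general type. We write $e$ for the topological Euler characteristic. For the Zariski decomposition and other notions from the theory of open surfaces we refer to \cite{Mi}. The following facts are known.

\begin{lem}\label{known}
Let $S=X\setminus D$ be a $\Q$-homology plane with a minimal SNC completion.
\begin{enumerate}
\item[{\rm(a)}] $S$ is affine and rational, and $D$ is a tree of rational curves which supports an ample divisor. The components of $D$ form a basis of $\Pic X\otimes\Q$. They form a basis of $\Pic X$ if $S$ is a $\Z$-homology plane \cite{F,GP}.
\item[{\rm(b)}] If $S$ is of general type, it contains no curve isomorphic to $\A^1$ \cite{Z1,MT}.
\item[{\rm(c)}] If $S$ is of general type, then by \cite[Lemma 1.3]{FZ} and \cite[4.3]{Pa}
\[
h(S)=(K_X+D)^2+2=h^0(2K_X+D).
\]
\end{enumerate}
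\end{lem}

Since $(K_X+D)\cdot D=-2$, adjunction and Noether's formula turn (c) into
\begin{equation}\label{ten}
h(S)=K_X\cdot(K_X+D)=10-\sum_i(D_i^2+3).
\end{equation}

A bicanonical form $s=f\,(dz_1\wedge dz_2)^2$ defines a measure $|s|$. Along an SNC divisor this measure is locally finite if and only if $s$ has at most simple poles. This gives the following.

\begin{lem}\label{integrable}
Let $S=U/G$ be a $\Q$-homology plane of general type, where the finite group $G$ acts freely on $U$. Then $h(S)$ is the dimension of the space of $G$-invariant regular bicanonical forms $s$ on $U$ with $\int_U|s|<\infty$.
\end{lem}

A smooth affine surface has no homology above degree $2$, and its $H_2$ is torsion free. Hence we obtain

\begin{lem}\label{criterion}
A smooth connected affine surface $S$ with $b_1(S)=0$ and $e(S)=1$ is a $\Q$-homology plane, and $H_2(S,\Z)=0$.
\end{lem}

The next lemma reduces Theorem 1 to a question about finite groups.

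\begin{lem}\label{product}
Let $S$ be a smooth affine surface whose universal cover is a bounded symmetric domain. Then $S\simeq(B_1\times B_2)/G$, where $B_1,B_2$ are smooth affine curves with $e(B_i)<0$ and $G$ is a finite group acting freely. The subgroup $G_0$ preserving the two factors has index at most $2$, and we may assume that it acts faithfully on each of them.
\end{lem}

\begin{proof}
The domain is the ball or the bidisk. Its invariant metric descends to a K\"ahler--Einstein metric of negative Ricci curvature on $S$. By the Schwarz lemma for volume forms \cite[\S2.4]{Ko}, the volume form of this metric is bounded near the boundary of an SNC completion by a multiple of the Poincar\'e volume form of a punctured bidisk. So $S$ has finite volume, and $\Gamma=\pi_1(S)$ is a non-uniform lattice.

Quotients of the ball by a lattice, and of the bidisk by an irreducible lattice, have normal compactifications with finite boundary. For the ball see \cite{SY,Mo}. For the bidisk the lattice is arithmetic \cite{Ma}, and \cite{BB} applies. All holomorphic functions on such a quotient are constant, whereas every finite cover of $S$ is affine.

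So the domain is the bidisk $\Delta^2$, and the factor-preserving subgroup of $\Gamma$ is a reducible lattice in ${\rm PSL}_2(\R)^2$. Its intersections $\Gamma_1,\Gamma_2$ with the two factors are then torsion free lattices, and $\Gamma_1\times\Gamma_2$ is normal of finite index in $\Gamma$. Put $B_i=\Delta/\Gamma_i$ and $G=\Gamma/(\Gamma_1\times\Gamma_2)$. By construction $G_0$ acts faithfully on each $B_i$.

Give $B_1\times B_2$ the algebraic structure pulled back from $S$. By the big Picard theorem both projections are algebraic, so this is the product structure. As the product is affine, so are $B_1$ and $B_2$.
\end{proof}

\section{The two surfaces}

We first describe $G_{16}$. It consists of the maps $z\mapsto i^kz+t$ with $2t=0$. The commutator $c=[x,y]$ is the translation by $\tau=\frac{1+i}2$, and we have
\begin{equation}\label{pres}
G_{16}=\langle x,y\mid x^2=y^4=1,\ [x,y]\mbox{ is central}\rangle.
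\end{equation}
Indeed, the relations give $c^2=[x^2,y]=1$, so the group on the right has order at most $16$. Put $C=\langle c\rangle$. The element $y^2$ is central, $(xy)^2=y^2c$, and the non-central conjugacy classes are cosets of $C$.

By (\ref{pres}), any pair of generators of orders $2$ and $4$ is the image of $(x,y)$ under an automorphism. In particular $\phi$ exists.

\begin{lem}\label{exist}
$S_9$ and $S_{16}$ are $\Q$-homology planes of general type, uniformized by the bidisk. The group $H_1(S_9,\Z)$ is a nontrivial $3$-group, and $H_1(S_{16},\Z)$ is a nontrivial $2$-group.
\end{lem}

\begin{proof}
A nonzero element $(a,b)\in G_9$ has a fixed point on the first factor only if $ab=0$, and on the second only if $a=\pm b$. So $G_9$ acts freely. We have $e(B)=-3$, and each factor has quotient $\A^1$.

The fixed points of $z\mapsto-z+t$ satisfy $2z=t$. Those of $z\mapsto\pm iz+t$ satisfy $2z=0$ if $t\in\{0,\tau\}$, and $2z=\tau$ otherwise. Hence the elements of $G_{16}$ with a fixed point on $B'$ form the set
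\[
\Sigma=\{1,y^2\}\cup xC\cup yC\cup y^{-1}C.
\]
Its image is
\[
\phi(\Sigma)=\{1,y^2c\}\cup xy^2C\cup xyC\cup(xy)^{-1}C.
\]
These sets meet only in $1$, so $G_{16}$ acts freely on $B'\times B'$. We have $e(B')=-4$. The four punctures form one orbit, so $B'/G_{16}\simeq\A^1$.

In both cases the quotient $S$ is smooth and affine, with $e(S)=1$. It is of general type and is covered by the bidisk, since it is a finite \'etale quotient of a product of hyperbolic curves.

Let $G$ be the group, and let $k$ be a field in which $|G|$ is invertible. Then $H^1(S,k)$ is the $G$-invariant part of $H^1$ of the product. This is zero because each factor has quotient $\A^1$. Now Lemma \ref{criterion} applies, and only primes dividing $|G|$ divide $|H_1(S,\Z)|$. Finally, $H_1(S,\Z)$ maps onto $G^{\rm ab}\ne0$.
\end{proof}

\section{Determination of the group}

In this section $S=(B_1\times B_2)/G$ is a $\Q$-homology plane, written as in Lemma \ref{product}. Put $\epsilon=[G:G_0]\in\{1,2\}$. Since $b_1(S)=0$, the affine curves $B_i/G_0$ have $b_1=0$. So both are isomorphic to $\A^1$.

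\begin{setup}\label{setup}
Let $\Sigma_i$ be the set of elements of $G_0$ with a fixed point on $B_i$. It is stable under conjugation and powers, and $\Sigma_1\cap\Sigma_2=\{1\}$.

The group $G_0$ is generated by local monodromies $g_1,\dots,g_r\in\Sigma_i$ of the cover $B_i\to\A^1$. We call the list $(m_1,\dots,m_r)$ of their orders the {\em type} of $B_i$, and put
\[
\chi_i=-\frac{e(B_i)}{|G_0|}=r-1-\sum_j\frac1{m_j}>0.
\]
If $\epsilon=2$, conjugation by an element of $G\setminus G_0$ exchanges $\Sigma_1$ and $\Sigma_2$, and the two types agree.
\end{setup}

\begin{lem}\label{types}
The numbers $n_i=1/\chi_i$ belong to $\{1,2,3,4,6\}$, and $|G_0|=\epsilon n_1n_2$. For $n_i>1$ the possible types are as follows.
\[
\begin{array}{c|c|c|c|c}
n_i&6&4&3&2\\ \hline
\mbox{type}&(2,3)&(2,4)&(3,3),\ (2,6)&(4,4),\ (3,6),\ (2,2,2)
\end{array}
\]
\end{lem}

\begin{proof}
The equality $e(S)=1$ reads $|G_0|\chi_1\chi_2=\epsilon$. If $\epsilon=1$, then $n_1=-e(B_2)$ and $n_2=-e(B_1)$. If $\epsilon=2$, then $e(B_1)^2=2|G_0|$ is even and $n_1=n_2=-e(B_1)/2$. So the $n_i$ are integers.

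For $r=2$ we solve $\frac1{m_1}+\frac1{m_2}+\frac1{n_i}=1$. For $r\ge3$ we have $\chi_i\ge\frac12$, with equality only for the type $(2,2,2)$.
\end{proof}

In particular $G_0$ is a nontrivial group of order $2^a3^b$, hence solvable.

\begin{lem}\label{odd}
Suppose that $\Sigma_1$ or $\Sigma_2$ contains no involution. Then $G=G_0\simeq G_9$ and both types are $(3,3)$.
\end{lem}

\begin{proof}
Say $\Sigma_1$ contains none. Then $G_0$ is generated by elements of odd order, so $G_0^{\rm ab}$ is a nontrivial $3$-group. As each $\Sigma_i$ generates $G_0$, each contains an element of order $3$. Thus $G_0$ has two non-conjugate subgroups of order $3$, and its Sylow $3$-subgroup is not cyclic.

By Lemma \ref{types} we get $n_1,n_2\in\{3,6\}$. Then $B_1$ has type $(3,3)$, and $|G_0|$ is $9$ or $18$. A group of order $18$ has a quotient of order $2$. Hence $|G_0|=9$, and the assertion follows.
\end{proof}

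\begin{lem}\label{even}
Suppose that $\Sigma_1$ and $\Sigma_2$ both contain involutions. Then $|G_0|$ is $16$ or $32$, and both types are $(2,4)$.
\end{lem}

\begin{proof}
The group $G_0$ has at least two conjugacy classes of involutions. So its Sylow $2$-subgroup $V$ is not cyclic.

Suppose that $|V|=4$. The normalizer of $V$ acts trivially on $V$, for otherwise the three involutions would be conjugate. By Burnside's transfer theorem $G_0$ maps onto $V$ with kernel of odd order. Two involutions with the same image are conjugate, by Sylow's theorem. Each $\Sigma_i$ generates $G_0$, so it contains two of the three classes of involutions. This contradicts $\Sigma_1\cap\Sigma_2=\{1\}$.

Thus $8$ divides $|G_0|$. If $\epsilon=1$, then $(n_1,n_2)$ is $(4,2)$, $(4,4)$ or $(6,4)$, up to order. If $\epsilon=2$, then $n_1=n_2$ is $2$, $4$ or $6$. We must exclude the orders $8$, $24$ and $72$.
\medskip

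{\sc Step 1.}\ Let $|G_0|=8$. In a group of order $8$ all elements of order $4$ have the same square. So one of the types, say the second, is $(2,2,2)$, and $G_0$ is dihedral or elementary abelian.

In the dihedral case $\Sigma_2$ contains both classes of reflections, while $\Sigma_1$ contains at least one. This is impossible.

In the elementary abelian case the type $(2,4)$ cannot occur, so $\epsilon=2$. An automorphism of order $2$ of $(\Z/2)^3$ then exchanges $\Sigma_1$ and $\Sigma_2$. It moves only four elements, but it has to move all six nontrivial elements of $\Sigma_1\cup\Sigma_2$. This is again impossible.
\medskip

{\sc Step 2.}\ Let $|G_0|$ be $24$ or $72$. We may assume that $B_1$ has type $(2,3)$. Let $H$ be the quotient of $G_0$ by its largest normal subgroup of odd order. Involutions of $G_0$ with conjugate images in $H$ are conjugate.

The group $H$ has order divisible by $8$ and is generated by two elements whose orders divide $2$ and $3$ respectively. So it is not a $2$-group. Its Fitting subgroup is a $2$-group of order at most $8$ which contains its own centralizer. The automorphism group of such a $2$-group has order not divisible by $9$. Hence $|H|=24$.

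The groups of order $24$ without a normal subgroup of order $3$ are $\mathfrak S_4$, $\mathfrak A_4\times\Z/2$ and ${\rm SL}_2(\F_3)$. The last has only one involution. In each of the other two, the involutions which generate the group together with an element of order $3$ form a single conjugacy class. This excludes $|G_0|=72$, where both types are $(2,3)$.

If $|G_0|=24$, the second type is $(2,4)$, so $G_0\simeq\mathfrak S_4$. An involution which generates $\mathfrak S_4$ together with a $3$-cycle or a $4$-cycle is a transposition. So $\Sigma_1$ and $\Sigma_2$ both contain the transpositions, a contradiction.
\end{proof}

\begin{lem}\label{sixteen}
In the situation of Lemma \ref{even}, let $(x,y)$ and $(x',y')$ be the monodromy generators for $B_1$ and $B_2$, of orders $2$ and $4$. Then $G=G_0$ is the group {\rm(\ref{pres})}. Moreover $x'\in xy^2C$ and $y'\in(xy)^{\pm1}C$, where $C=[G,G]$.
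\end{lem}

\begin{proof}
The abelianization of $G_0$ is $(\Z/2)^2$ or $\Z/2\times\Z/4$. In the first case $G_0$ is dihedral, semidihedral or generalized quaternion \cite[Theorem 5.4.5]{Go}. Then $y'^2=y^2$, which is impossible.

So we are in the second case, and $C=[G_0,G_0]$ has order $2$ or $4$. Since $x',y'$ generate $G_0/C$, we have
\[
x'\in xC\cup xy^2C,\qquad y'\in y^{\pm1}C\cup(xy)^{\pm1}C.
\]
Write $g^y=y^{-1}gy$ and define $c$ by $x^y=xc$. Then $C$ is the normal closure of $c$. The element $x$ inverts $c$, and $y^2$ centralizes $C$. Put $d=cc^y$, so that $x^{y^2}=xd$.

Suppose that $C$ is cyclic of order $4$. Then $d\in\langle c^2\rangle$, and we compute
\[
xy^2x=y^2d,\qquad(xy)^2=y^2(c^y)^{-1}.
\]
The square of any element of $xyC$ lies in $(xy)^2\langle c^2\rangle$, so it has order $4$. Hence $y'\in y^{\pm1}C$ and $y'^2\in\{y^2,y^2d\}$. Thus $y'^2$ is conjugate to $y^2$, a contradiction.

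Suppose that $C\simeq(\Z/2)^2$. Then $C=\{1,c,c^y,d\}$, and $x$ centralizes $C$. The conjugates of $x$ by the powers of $y$ are $x,xc,xd,xcd$, and they fill the coset $xC$. Every element of $xy^2C$ has square $d\ne1$. So $x'$ is conjugate to $x$, again a contradiction.

Therefore $|C|=2$ and $|G_0|=16$. This gives $\epsilon=1$ and the presentation (\ref{pres}). The elements of $xC$ are conjugate to $x$, and those of $y^{\pm1}C$ have square $y^2$. The last assertion follows.
\end{proof}

\section{Proof of Theorem 1}

The first assertion is Lemma \ref{exist}; the two surfaces are distinguished by $H_1$. By Lemma \ref{product} and the previous section, it remains to show that each of the groups $G_9$ and $G_{16}$ gives at most one surface.

Both covers $B_i\to\A^1$ have two branch points, which we may place at $0$ and $1$. By Riemann's existence theorem, each $G$-curve $B_i$ is determined by its pair of monodromies up to simultaneous conjugation. The surface $S$ does not change if we apply an automorphism of $G$ to both pairs, or if we exchange $B_1$ and $B_2$.

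Let $G=G_9$, written additively, with pairs $\{g_1,g_2\}$ and $\{h_1,h_2\}$. These four elements generate four distinct subgroups. So we may assume that $h_1=\pm(g_1+g_2)$ and $h_2=\pm(g_1-g_2)$. After renumbering $g_1,g_2$ we have $h_2=g_1-g_2$. Thus the data are determined, up to an automorphism of $G$, by whether the sum of the first pair belongs to the second pair.

If it does, then $h_1+h_2=-g_1$ does not belong to the first pair. So exchanging $B_1$ and $B_2$ turns one possibility into the other, and there is only one surface.

Let $G=G_{16}$, with pairs $(x,y)$ and $(x',y')$ as in Lemma \ref{sixteen}. The four inner automorphisms permute transitively the four lifts of a generating pair of $G/C$. So the data are determined, up to an automorphism, by the sign in $y'\equiv(xy)^{\pm1}\bmod C$.

If $y'\equiv xy$, then $x'y'\equiv y^{-1}$, that is, $y\equiv(x'y')^{-1}$. So exchanging $B_1$ and $B_2$ reverses the sign. Again there is only one surface. \hfill$\Box$

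\section{Proof of Theorem 2}

The bidisk is complete hyperbolic and contractible, and the fundamental groups of $B$ and $B'$ are free of rank $4$ and $5$. This gives (1) and (2). Assertion (3) follows from Lemmas \ref{criterion} and \ref{exist}.

For (4) we use the Chevalley--Weil theorem and Siegel's theorem \cite{Se}. By the first, all integral points of a model of $S$ lift to the finite \'etale cover $B\times B$ or $B'\times B'$, over one fixed finitely generated subring of a number field. By the second, the affine curves $B$ and $B'$ of genus $1$ have only finitely many points over that ring.

For (5) we apply Lemma \ref{integrable}. On $B$ the form $\eta=du/v^2$ extends holomorphically to the projective cubic, and $v$ has simple poles at the three punctures. Let $\eta'=du'/v'^2$. An element $(a,b)\in G_9$ multiplies $\eta$ by $\zeta^{a+b}$ and $\eta'$ by $\zeta^{-a}$. Hence
\[
v\,(\eta\wedge\eta')^2
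\]
is an invariant integrable bicanonical form on $B\times B$, and $h(S_9)>0$.

On $B'$ the form $dz^2$ transforms by the character $\lambda$ with $\lambda(x)=1$ and $\lambda(y)=-1$. We have $\lambda\circ\phi=\lambda$. So the integrable form $(dz\wedge dz')^2$ on $B'\times B'$ is invariant, and $h(S_{16})>0$. \hfill$\Box$

\section{Proof of Theorem 3}

Put $A=K_X+D$ and $\SE=\Omega^1_X(\log D)$. Then $A$ is big, $c_1(\SE)=A$ and $c_2(\SE)=e(S)=1$. Let $\End_0\SE\simeq S^2\SE(-A)$ be the bundle of trace-free endomorphisms.

\begin{lem}\label{vanishing}
$H^2(X,\End_0\SE)=0$.
\end{lem}

\begin{proof}
By Serre duality we must show that $S^2\SE(-D)$ has no nonzero section $q$. The discriminant of $q$ is a section of $2A-2D=2K_X$. It vanishes because $X$ is rational. So $q=g\alpha^2$ for a rational function $g$ and a rational $1$-form $\alpha$.

Choose a generically finite morphism $\pi:W\to X$ from a smooth projective surface such that $\sqrt g$ is rational on $W$ and $D_W=\pi^{-1}(D)$ is SNC. Put $\theta=\sqrt g\,\pi^*\alpha$. Then $\theta^2$ is a section of $S^2\Omega^1_W(\log D_W)$ which vanishes along $D_W$. Hence $\theta$ is a section of $\Omega^1_W(\log D_W)(-D_W)$. In other words, $\theta$ is holomorphic and restricts to zero on every component of $D_W$.

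The real $(1,1)$-class $\xi=[i\theta\wedge\bar\theta]$ is nonzero, and $\xi^2=0$. If $H$ is an ample divisor supported on $D$, then $\xi\cdot\pi^*H=0$ and $(\pi^*H)^2>0$. This contradicts the Hodge index theorem.
\end{proof}

\begin{lem}\label{bound}
$h(S)\le3$.
\end{lem}

\begin{proof}
By Riemann--Roch and Lemma \ref{known}~(c),
\[
\chi(\End_0\SE)=3+A^2-4=h(S)-3.
\]
If $H^0(\End_0\SE)=0$, we are done by Lemma \ref{vanishing}. So let $\sigma$ be a nonzero trace-free endomorphism of $\SE$. Its determinant is constant. We use the Bogomolov--Sommese theorem: no invertible subsheaf of $\SE$ is big \cite[6.9]{EV}.

If $\sigma$ is nilpotent with kernel $L$, it induces a nonzero map $\SE/L\to L$. Then $2L-A$ is effective and $L$ is big, which is impossible. Hence $\sigma$ has two distinct eigenvalues, and $\SE=L\oplus M$ with $L+M=A$ and $L\cdot M=1$.

If $L^2>0$, then $L$ or $-L$ is big, and in the latter case $M=A-L$ is big. So $L^2\le0$, and likewise $M^2\le0$. Since $h(S)=L^2+M^2+4$, we need only exclude $L^2=M^2=0$.

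In that case $L$ and $M$ lie in the same half of the closed cone $\{v^2\ge0\}$. It is the half containing the ample classes, because $A$ is big. The rational tree $D$ has a component $T$ with $A\cdot T<0$, and necessarily $T^2<0$. We may assume that $L\cdot T<0$. Put
\[
L'=L-\frac{L\cdot T}{T^2}\,T.
\]
Then $L'^2=L'\cdot L>0$, so $L'$ is big. As $L-L'$ is effective, $L$ is big too. This is a contradiction.
\end{proof}

\begin{lem}\label{hesse}
There is a $\Q$-homology plane of general type with $h(S)=2$.
\end{lem}

\begin{proof}
Let $U\subset\BP^2$ be the complement of the dual Hesse arrangement
\[
\delta=(z_0^3-z_1^3)(z_1^3-z_2^3)(z_2^3-z_0^3)=0.
\]
The nine lines meet only in twelve triple points, so $e(U)=9$. The cyclic permutation and ${\rm diag}(1,\zeta,\zeta^2)$ generate a group $(\Z/3)^2$ acting on $\BP^2$. The fixed points of its nontrivial elements are among the triple points, and it permutes the lines transitively. So the quotient $S$ of $U$ is smooth, with $e(S)=1$ and $b_1(S)=0$.

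Let $\Omega$ be the Euler $2$-form of degree $3$. Since $|\delta|^{-1}$ is locally integrable at an ordinary triple point, the integrable bicanonical forms on $U$ are the forms $f\Omega^2/\delta$ with $f$ a cubic. In particular $U$ and $S$ are of general type. The invariant forms are spanned by those with $f=z_0z_1z_2$ and $f=z_0^3+z_1^3+z_2^3$. Now apply Lemmas \ref{criterion} and \ref{integrable}.
\end{proof}

Together with Lemma \ref{known}~(c), these lemmas prove (1).

In (2), negativity implies $h(S)=0$ by Lemma \ref{known}~(c). The last sentence of (2) follows from the equivalence, from (\ref{ten}), and from Pe\l ka's theorem that his list consists exactly of the surfaces satisfying negativity. It remains to show that the following situation is impossible.

\begin{setup}\label{model}
$S$ is a $\Z$-homology plane of general type, $h^0(2K_X+D)=0$, and $2K_X+D$ is pseudo-effective.

We contract successively the $(-1)$-curves in the negative part of the Zariski decomposition of $2K_X+D$ and of its images. This gives $\psi:X\to Y$. Put $K=K_Y$, $D_Y=\psi_*D$ and $N=2K+D_Y$. The negative part $N^-$ of $N$ contains no $(-1)$-curve.
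\end{setup}

The positive part of $2K_X+D$ is the pull-back of that of $N$, so $h^0(N)=0$. The divisor $D_Y$ is reduced and connected, and it supports an ample divisor. It need not be SNC.

By a {\em $(-2)$-twig} we mean a chain $T=T_1+\dots+T_j$ of smooth rational $(-2)$-curves in $D_Y$ with $T\cdot(D_Y-T)=T_j\cdot(D_Y-T)=1$. The maximal $(-2)$-twigs are disjoint, because $D_Y$ is not negative definite. Let $\Theta$ be their sum, and let $R$ be the sum of their barks
\[
\sum_{i=1}^j\frac{j+1-i}{j+1}\,T_i.
\]
Then $P=N-R$ is orthogonal to every component of $\Theta$, and $K\cdot R=0$.

\begin{lem}\label{primitive}
If a $\Q$-divisor supported on $\Theta$ is numerically equivalent to an integral divisor, then its coefficients are integers.
\end{lem}

\begin{proof}
The components of $D$ form a basis of $\Pic X$. So it is enough to show that $\psi^{-1}(\Theta)\subset D$.

Let $\Gamma\not\subset D$ be a curve contracted to a point $q\in\Theta$. The point $q$ is a smooth point of $D_Y$, or a node whose removal disconnects $D_Y$. So $\Gamma$ lies on no loop of $\psi^{-1}(D_Y)$, and this divisor is SNC along $\Gamma$. As $D$ is connected and $S$ is affine, we get $\Gamma\cdot D=1$. Then $\Gamma\cap S\simeq\A^1$, contrary to Lemma \ref{known}~(b).
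\end{proof}

\begin{lem}\label{nef}
$P$ is nef and $P^2=0$.
\end{lem}

\begin{proof}
Suppose that $P\cdot\Gamma<0$ for an irreducible curve $\Gamma$. Since $R\le N^-$, the curve $\Gamma$ is a component of $N^-$. It is therefore a negative curve other than a $(-1)$-curve, so $K\cdot\Gamma\ge0$. As $P=2K+(D_Y-R)$, it is a component of $D_Y-\Theta$.

Put $\beta=\Gamma\cdot(D_Y-\Theta-\Gamma)$. Put $s=\sum\frac j{j+1}$, where $j$ runs over the lengths of the maximal $(-2)$-twigs meeting $\Gamma$. By adjunction,
\[
P\cdot\Gamma=K\cdot\Gamma+2p_a(\Gamma)-2+\beta+s.
\]
So $\Gamma\simeq\BP^1$ and $K\cdot\Gamma+\beta+s<2$. If $\beta=0$, then $D_Y=\Gamma+\Theta$ and $\Gamma^2+s<0$, so $D_Y$ is negative definite. If $\beta=1$, then $\Gamma$ is a $(-2)$-curve meeting at most one maximal $(-2)$-twig, so $\Gamma\subset\Theta$. Both are impossible, and $P$ is nef.

Put $h'=\chi(N)$. Since $K+D_Y$ is big we have $h^2(N)=0$, whence $h'\le h^0(N)=0$. Put $k=p_a(D_Y)-K^2$. Riemann--Roch gives
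\[
K\cdot N=h'-k,\qquad\chi(K+N)=2h'-k.
\]

Suppose that $P^2>0$. As $\lceil P\rceil=N$, the Kawamata--Viehweg theorem gives $\chi(K+N)\ge0$, so $k\le2h'\le0$. Hence $K^2\ge p_a(D_Y)\ge0$, and $-K$ is effective by Riemann--Roch. On the other hand $K\cdot P=h'-k\ge0$. It follows that $K\cdot P=0$. The Hodge index theorem now gives $K^2<0$, a contradiction.
\end{proof}

We can now finish the proof. If $P\equiv0$, then $R\equiv N$. Lemma \ref{primitive} gives $R=0$, so $N\sim0$, contrary to $h^0(N)=0$.

Thus $P\not\equiv0$, and $D_Y\cdot P>0$. From $N\cdot P=0$ we obtain $K\cdot P<0$. By Riemann--Roch a multiple of $P$ moves, so $P\equiv\mu\Phi$ for a fiber $\Phi$ of a $\BP^1$-fibration of $Y$. Here $2\mu=-K\cdot N$ is a positive integer, and $\Theta$ is contained in fibers.

By Lemma \ref{primitive} the divisor $2R$ is integral. So every maximal $(-2)$-twig is a single curve, and
\[
N\equiv\mu\Phi+\tfrac12\Theta.
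\]
If $\mu$ is an integer, the same lemma gives $\Theta=0$ and $N$ is effective. Hence $\mu-\frac12$ is a non-negative integer, and $\Phi+\Theta$ is divisible by $2$ in $\Pic Y$. Since the fibration has a section, $\Theta\ne0$.

Let $F$ be a fiber meeting $\Theta$, and let $\Theta_F$ be the part of $\Theta$ contained in $F$. Then $\Theta_F$ has even intersection with every component of $F$. The lattice spanned by these components is unimodular modulo $\Z F$, as one sees by contracting $F$ to a smooth fiber. Therefore the coefficients of $\Theta_F$ and of $F$ agree modulo $2$.

If there were two such fibers $F$ and $F'$, the class of $\frac12(\Theta_F+\Theta_{F'})$ would be integral, contrary to Lemma \ref{primitive}. So $\Theta=\Theta_F$, and
\[
N\sim(\mu-\tfrac12)F+\tfrac12(F+\Theta).
\]
The right side is an effective integral divisor. This contradicts $h^0(N)=0$ and proves Theorem 3. \hfill$\Box$

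\begin{thebibliography}{GKMR}
\bibitem[BB]{BB} W.L. Baily and A. Borel, Compactification of arithmetic quotients of bounded symmetric domains, Ann. of Math. 84 (1966).
\bibitem[BCG]{BCG} I. Bauer, F. Catanese and F. Grunewald, The classification of surfaces with $p_g=q=0$ isogenous to a product of curves, Pure Appl. Math. Q. 4 (2008).
\bibitem[Be]{Be} A. Beauville, Surfaces alg\'ebriques complexes, Ast\'erisque 54 (1978).
\bibitem[BH]{BH} I. Biswas and B. Hajra, On Stein spaces with finite homotopy rank-sum, arXiv:2502.18751.
\bibitem[C]{C} F. Catanese, Fibred surfaces, varieties isogenous to a product and related moduli spaces, Amer. J. Math. 122 (2000).
\bibitem[EV]{EV} H. Esnault and E. Viehweg, Lectures on vanishing theorems, Birkh\"auser, 1992.
\bibitem[F]{F} T. Fujita, On the topology of non-complete algebraic surfaces, J. Fac. Sci. Univ. Tokyo 29 (1982).
\bibitem[FZ]{FZ} H. Flenner and M. Zaidenberg, $\Q$-acyclic surfaces and their deformations, Contemp. Math. 162 (1994).
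\bibitem[GKMR]{GKMR} R.V. Gurjar, M. Koras, M. Miyanishi and P. Russell, A homology plane of general type can have at most a cyclic quotient singularity, J. Algebraic Geom. 23 (2014).
\bibitem[Go]{Go} D. Gorenstein, Finite groups, 2nd ed., Chelsea, 1980.
\bibitem[GP]{GP} R.V. Gurjar and C.R. Pradeep, $\Q$-homology planes are rational III, Osaka J. Math. 36 (1999).
\bibitem[Ko]{Ko} S. Kobayashi, Hyperbolic complex spaces, Springer, 1998.
\bibitem[Ma]{Ma} G.A. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.
\bibitem[Mi]{Mi} M. Miyanishi, Open algebraic surfaces, CRM Monograph Series 12, 2001.
\bibitem[Mo]{Mo} N. Mok, Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume, Progr. Math. 296 (2012).
\bibitem[MT]{MT} M. Miyanishi and S. Tsunoda, Absence of the affine lines on the homology planes of general type, J. Math. Kyoto Univ. 32 (1992).
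\bibitem[Pa]{Pa} K. Palka, Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture, J. Reine Angew. Math. 747 (2019).
\bibitem[Pe]{Pe} T. Pe\l ka, Smooth $\Q$-homology planes satisfying the Negativity Conjecture, arXiv:2111.09778.
\bibitem[Se]{Se} J.-P. Serre, Lectures on the Mordell--Weil theorem, Vieweg, 1989.
\bibitem[SY]{SY} Y.-T. Siu and S.-T. Yau, Compactification of negatively curved complete K\"ahler manifolds of finite volume, Ann. of Math. Stud. 102 (1982).
\bibitem[Z1]{Z1} M. Zaidenberg, Isotrivial families of curves on affine surfaces and characterization of the affine plane, Math. USSR Izv. 30 (1988).
\bibitem[Z2]{Z2} M. Zaidenberg, Selected problems, in: Open problems on open algebraic varieties (Montreal 1994 problems).
\end{thebibliography}
\end{document}
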